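\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[hidelinks]{hyperref}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\floatname{algorithm}{Algorithm}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Vertex Potentials Compute Exact Maximum Flow\\ in Sublinear Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In a network with logarithmic bandwidth, checking a maximum flow has been far cheaper than finding one. Trabelsi recently showed that one short potential per vertex lets the network verify the exact value in a single round. The best general bound for computing that value was $n^{1+o(1)}$ rounds, already at logarithmic diameter. We break this barrier. On any network with $n$ vertices and diameter $D$, we solve the following problems with polynomially bounded integer data in
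\[
n^{o(1)}\bigl(n^{9/10}+\sqrt n\,D\bigr)
\]
randomized CONGEST rounds:
\begin{itemize}
\item \textbf{Flows and cuts.} Exact directed maximum flow, minimum $st$-cut, and minimum-cost flow, at every edge density.
\item \textbf{Matchings.} Exact maximum-weight bipartite matching.
\item \textbf{Proof labels.} Construction of Trabelsi's certificate by the network itself.
\end{itemize}
The main tool is an interior-point method for graphs glued from clusters along $r$ boundary vertices. It takes $n^{1/2+o(1)}$ steps, but solves only $\sqrt r\,n^{o(1)}$ linear systems on the whole graph.
\end{abstract}

\section{Introduction}
Trabelsi~\cite{Tra26} proved that the exact maximum-flow value of a directed graph is certified by $n$ rounded vertex potentials. Each arc carries its capacity times the clipped potential drop along it, and each vertex checks that flow is nearly conserved. In a distributed network this check takes one round. The potentials, however, come from a prover who sees the whole graph. We study what the network can do without one.

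The standard setting is the CONGEST model, where each link carries $O(\log n)$ bits per round. Here maximum flow requires $\widetilde\Omega(\sqrt n+D)$ rounds~\cite{DHK12}, and this is almost attained for approximate flow in undirected graphs~\cite{GKK15}. Exact directed flow has been much slower. Forster, Goranci, Liu, Peng, Sun, and Ye~\cite{FGL21} solve Laplacian systems in $n^{o(1)}(\sqrt n+D)$ rounds, and obtain sublinear flow algorithms for very sparse graphs with unit capacities. De Vos~\cite{dV23} combines their solver with the $\tO(\sqrt n)$-step interior-point method of Lee and Sidford~\cite{LS14}. His bound of $n^{1/2+o(1)}(\sqrt n+D)$ rounds is the best general one we know of. It improves on networks with faster solvers, such as planar graphs and expanders, but is at least linear in general. This raises the question:
\begin{center}
\emph{Can every low-diameter network compute an exact maximum flow in $o(n)$ rounds?}
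\end{center}

Neither factor in de Vos's bound is easy to reduce. The cost of a Laplacian solve is almost optimal~\cite{FGL21}, and $\sqrt n$ steps is a long-standing barrier for interior-point methods. We keep both factors and avoid paying their product. With suitable barrier weights, the expensive part of each linear system changes so slowly that an old solution can be reused.

\begin{theorem}[Sublinear exact flow; see Section~\ref{sec:flows}]\label{thm:main}
Consider a directed minimum-cost flow instance with polynomially bounded integer capacities, costs, and demands, on a network with $n$ vertices and diameter $D$. A randomized CONGEST algorithm finds an integral optimal flow, or reports infeasibility, with high probability in $n^{o(1)}(n^{9/10}+\sqrt n\,D)$ rounds.
\end{theorem}

The bound is polynomially sublinear whenever $D\le n^{1/2-\Omega(1)}$. For larger diameters it only matches~\cite{dV23}.

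\subsection{Results}

\begin{table}[H]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Exact directed flow} & \textbf{Previous bound} & \textbf{Here}\\
\midrule
General capacities & $n+\sqrt n\,D$ \cite{dV23} & $n^{9/10}+\sqrt n\,D$\\
Unit capacities, $m=O(n)$, $D=n^{o(1)}$ & $n^{13/14}$ \cite{FGL21} & $n^{9/10}$\\
General capacities, known topology & $n+\sqrt n\,D$ \cite{dV23} & $n^{5/6}+\sqrt n\,D$ (Remark~\ref{rem:known})\\
\bottomrule
\end{tabular}
\caption{Worst-case CONGEST rounds, up to $n^{o(1)}$ factors.}
\end{table}

\paragraph{Few global solves.}
Partition the links into clusters. A \emph{local solve} handles one Laplacian system inside each cluster, while a \emph{global solve} handles one on the whole network. The boundary size counts the vertices shared between clusters, with multiplicity (Definition~\ref{def:division}).

\begin{theorem}[Few global solves; see Section~\ref{sec:method}]\label{thm:solves}
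Suppose that a division of boundary size at most $r\le n^{1-\Omega(1)}$ is given. After $O(D)$ rounds of setup, minimum-cost flow can be solved with high probability using $\sqrt r\,n^{o(1)}$ global solves, together with $n^{1/2+o(1)}$ local solves, global sums, and ordinary rounds.
\end{theorem}

Lemma~\ref{lem:division} shows that every network has a division with $r=\tO(n^{4/5})$ whose local solves take $n^{2/5+o(1)}$ rounds. Theorem~\ref{thm:main} follows.

\paragraph{Cuts, matchings, and labels.}
The same algorithm removes the prover from Trabelsi's certificate.

\begin{corollary}[See Sections~\ref{sec:flows} and~\ref{sec:labels}]\label{cor:apps}
Within the bounds of Theorem~\ref{thm:main}, a network can compute a maximum $st$-flow, a minimum $st$-cut, a maximum-weight bipartite matching, and potentials accepted by the verifier of~\cite[Theorem~1.1]{Tra26}.
\end{corollary}

\subsection{Technical overview}

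\paragraph{Smooth clipping.}
As in~\cite{Tra26}, the flow on an arc is a function of its potential drop, and conservation holds only approximately. We replace clipping by an arctangent whose width is set by a weight $w_e$. The slope of this function is the \emph{conductance} $g_e$. Each step increases the influence of the costs and corrects the potentials by a Laplacian system with these conductances. It changes $\log g$ by less than one in the $w$-weighted Euclidean norm, and about $(\sum_ew_e)^{1/2}$ steps suffice.

\paragraph{Slowing down the boundary.}
Once the correction is known on the boundary, a local solve finds the rest. The boundary values span a space of currents of dimension at most $r$. We give each arc an additional weight of $K=n/r$ times an upper bound on its leverage in this space. This costs only $O(n)$ total weight, and it makes the space rotate at speed $K^{-1/2}$. The space is therefore almost fixed for about $\sqrt K$ steps. The upper bound is computed inside the clusters, as the difference between the leverage with free boundary and with grounded boundary.

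The right-hand side is almost fixed too. Apart from a set of arcs of small total weight, it remains close to a combination of $n^{o(1)}$ vectors known in advance. A set of small weight has little leverage in the boundary space, so it can be ignored there. One batch of global solves thus serves about $\sqrt K$ steps.

\paragraph{Tracking the weights.}
The desired weights depend on the conductances, which depend on the weights. We show that this feedback has norm at most one. Evaluating leverage at $g^{1-\eps}$ makes it a strict contraction, but raises a new difficulty: a difference of leverage scores can change by a large factor under a small change of $g$. We therefore add the weights for several exponents, and bound the weight at $g$ itself by extrapolation.

\paragraph{Earlier ideas.}
Leverage-based barrier weights, the trigonometric barrier behind the arctangent, and the tracking of noisy weights by a soft maximum in a mixed norm are due to Lee and Sidford~\cite{LS14}. Slightly altered exponents give contraction there and in~\cite{BLSS20}. Lazily updated right-hand sides are standard in robust interior-point methods~\cite{CLS19,BLSS20}. Sequential flow algorithms maintain Schur complements onto a boundary across steps~\cite{GLP21,DGG22}. The new ingredients here are the boundary weights and their analysis, which let us leave the boundary system untouched for a whole phase.

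\section{Preliminaries}
The network is connected and undirected, and local computation is free. The instance has a set $E$ of $m=n^{O(1)}$ arcs, each running along a link. Parallel arcs are allowed. An arc is known to its tail, which also outputs its flow. A \emph{global sum} adds one number per vertex and announces the result, in $O(D)$ rounds. We assume throughout that $n$ is sufficiently large.

Let $B$ be the incidence matrix, so that $Bf$ is net outflow and $B^\top y$ is the vector of potential drops. Products and functions of vectors act coordinatewise, and logarithms are natural. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|x\|_w=\|\sqrt w\,x\|$, and $w(F)=\sum_{e\in F}w_e$. The entrywise product of matrices is $\circ$. By the Schur product theorem, it preserves positive semidefiniteness. Finally, $\clip(x,a,b)=\min\{b,\max\{a,x\}\}$.

\begin{definition}[Division]\label{def:division}
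A division is a partition of the links into clusters. Its boundary $T$ consists of the vertices lying in at least two clusters, together with one arbitrary vertex. Its boundary size is the number of pairs of a cluster and a vertex of $T$ in it.

A global solve solves a consistent Laplacian system on the network. A local solve does so in all clusters at once, for the cluster's Laplacian or its princip submatrix with $T$ deleted. Conductances lie in $[n^{-O(1)},n^{O(1)}]$, and the error is any prescribed inverse polynomial.
\end{definition}

\paragraph{Distributed tools.}
Section~\ref{sec:apps} uses the following results, each holding with high probability.
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item A global solve takes $n^{o(1)}(\sqrt n+D)$ rounds~\cite{FGL21}.
\item It takes $n^{o(1)}$ rounds in the hybrid model, where each vertex may also send and receive $O(\log n)$ messages per round to and from arbitrary vertices~\cite{ALH22}.
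\item In $\tO(\phi^{-4})$ rounds, a graph can partition its vertices into parts inducing subgraphs of conductance at least $\phi$, cutting an $\tO(\phi)$ fraction of its edges~\cite{CMPS25}.
\item In a graph of conductance $\phi$, messages addressed by identifier can be delivered in $\phi^{-2}n^{o(1)}$ rounds if every vertex sends and receives $n^{o(1)}$ of them~\cite{GKS17,GL18}.
\item Directed single-source distances with polynomially bounded integer lengths and no negative cycle take $n^{o(1)}(\sqrt n+D+n^{2/5}D^{2/5})$ rounds~\cite{ABC24}.
\end{enumerate}

\begin{lemma}[Normal form]\label{lem:normal}
In $O(D)$ rounds, minimum-cost flow reduces to
\begin{equation}\label{eq:lp}
\min\{c^\top f:\ Bf=0,\ |f|\le\tfrac\pi2u\},
\end{equation}
where every link carries an arc, $1/\pi\le u\le n^{O(1)}$, and $|c|\le n^{O(1)}$. With high probability, every feasible $f$ whose cost is within $1/4$ of optimal has $f+\frac\pi2u$ coordinatewise within $1/4$ of an integral optimal flow.
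\end{lemma}
\begin{proof}
Delete arcs of capacity zero, and add two opposite auxiliary arcs of capacity one on every link. Fill every arc to half its capacity and route the remaining demand on a breadth-first tree. Where a tree link carries an amount $a>0$, add an auxiliary arc of integer capacity $2a$. The half-capacity flow is now feasible. Subtracting it gives~\eqref{eq:lp}, with $\pi u$ the capacity vector. Give auxiliary arcs a cost exceeding $n$ times every original absolute cost. By cycle decomposition, an optimum uses them exactly when the original instance is infeasible.

Next isolate the optimum as in~\cite{GSW12}. For a large polynomial $M$, multiply all costs by $2nM$ and add independent uniform integers from $[1,M]$. Negative residual cycles stay negative, so each new optimum is an old one. Fix the other costs and one of the two bounds on $f_e$. The optimal values of $f_e$ are nonincreasing in $c_e$. Hence at most one value of $c_e$ admits one optimum at that bound and another off it. With probability at least $1-2m/M$, all optima therefore meet the same bounds. The optimum is then unique, and so it is integral.

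Every nontrivial cycle in its residual graph now costs at least one. Decomposing the difference into such cycles shows that any feasible flow differs from the optimum, on each arc, by at most its additional cost.
\end{proof}

\section{The flow algorithm}\label{sec:method}
This section proves Theorem~\ref{thm:solves}. Put $K=n/r$, $p=\lceil\sqrt{\log n}\rceil$, and $\eps=e^{-Cp}=n^{-o(1)}$ for a large constant $C$. The other parameters are
\[
\lambda=\eps^{-2},\qquad \delta=\eps^4,\qquad \eta=\eps^5,\qquad \alpha=\eps^7,\qquad
\theta=\eps^{10}/\sqrt n,\qquad k=\lfloor\eps^{10}\sqrt K\rfloor\ge1 .
\]
A \emph{state} consists of vertex potentials $y$, arc weights $w>0$, and public scalars $\beta\ge0$ and $\kappa\in[1,K]$. It defines
\begin{equation}\label{eq:state}
s=B^\top y-\beta c,\quad q=\frac{us}{w},\quad f=u\arctan q,\quad
g=\frac{u^2}{w(1+q^2)},\quad \chi=\frac q{\sqrt{1+q^2}} .
\end{equation}
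Thus $f$ always respects the capacities, $|\chi|<1$, and $\sqrt g\,s=\sqrt w\,\chi$.

\subsection{The weights (contraction and domination)}
For conductances $g>0$, let $A=\diag(\sqrt g)B^\top$ and $L=A^\top A$. Let $P$ be the orthogonal projection onto the range of $A$, and $Q$ the projection onto $\{Ay:y|_T=0\}$. Define $R$ like $P$, but in the disjoint union of the clusters, where a boundary vertex may take a different potential in each cluster. The ranges of $Q$, $P$, and $R$ are nested. Hence
\[
Z=P-Q\qquad\text{and}\qquad S=R-Q
\]
are projections, with $Z\preceq S$, $\operatorname{tr}S\le r$, and $\operatorname{tr}Q\le n$. The target weights are
\begin{equation}\label{eq:tau}
\tau(g)=\frac1m+\sum_{j=1}^p\sigma(g^{1-j\eps}),\qquad\text{where }\ \sigma(g)_e=Q_{ee}+\kappa S_{ee}.
\end{equation}
They sum to at most $3pn$.

Multiplication by $Q$ or $R$ is one local solve, and $\sigma_e=\|Q\one_e\|^2+\kappa\|S\one_e\|^2$. Apply $Q$ and $S$ to $O(\delta^{-2}\log n)$ fresh random sign vectors and average the squared entries. By the Johnson--Lindenstrauss lemma~\cite{Ach03}, $n^{o(1)}$ local solves then estimate $\log\tau$ within $\delta$ on every arc, with high probability. From now on we assume that all estimates and solves succeed.

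For a direction $x\in\mathbb R^E$, let $\partial$ denote the derivative at $t=0$ when $g$ is replaced by $ge^{tx}$. Write $X=\diag(x)$. Differentiating the formula $U(U^\top U)^{-1}U^\top$ for a projection gives
\begin{equation}\label{eq:dproj}
\partial\Pi=\tfrac12(X\Pi+\Pi X)-\Pi X\Pi\qquad(\Pi\in\{Q,R\}).
\end{equation}

\begin{lemma}[Contraction]\label{lem:contract}
For every $g$ and $x$,
\[
\|\partial\log\tau\|_\tau\le(1-\eps)\|x\|_\tau,\qquad
\|\partial\log\tau\|_\infty\le(1-\eps)\|x\|_\infty+\sqrt2\,\|x\|_\tau .
\]
\end{lemma}
\begin{proof}
The diagonal of~\eqref{eq:dproj} gives $\partial\sigma=(\diag(\sigma)-N)x$, where
\[
N=Q\circ Q+\kappa(R\circ R-Q\circ Q)=Q\circ Q+\kappa\,S\circ(S+2Q).
\]
Since $0\preceq Q\preceq I$ and $0\preceq S+2Q\preceq2I$, the Schur product theorem gives $0\preceq N\preceq2\diag(\sigma)$. The $j$th term of~\eqref{eq:tau} has the same form of derivative, multiplied by $1-j\eps$. Thus $\partial\tau=Mx$ for a symmetric matrix $M$ between $-(1-\eps)\diag(\tau)$ and $(1-\eps)\diag(\tau)$. This proves the first bound.

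Since $\kappa\ge1$, we also have $N_{ee}\le\sigma_e^2$. Cauchy--Schwarz yields
\[
|(Nx)_e|\le\sqrt{N_{ee}}\,\sqrt{x^\top Nx}\le\sqrt2\,\sigma_e\|x\|_\sigma .
\]
Summing over the terms of~\eqref{eq:tau} proves the second bound.
\end{proof}

\begin{lemma}[Domination]\label{lem:dominate}
If $\|\log g\|_\infty\le\log^2n$, then $\sigma(g)\le2^p\tau(g)$.
\end{lemma}
\begin{proof}
Fix $e$ and let $F(z)=\sigma(g^{1-z})_e$. Let $U$ be an orthonormal basis for the range of $Q$ or $R$ at $g$, and put $Y=\diag(g^{-z})$. At conductances $g^{1-z}$, that projection has diagonal entry $Y_{ee}(U(U^\top YU)^{-1}U^\top)_{ee}$. For complex $|z|\le1/(3\log^2n)$ we have $\|Y-I\|\le1/2$. The entry is therefore analytic in this disk and has modulus at most $3$. Hence $|F|\le6n$ there.

Cauchy's estimate gives $|F^{(p)}|\le6n\,p!\,(6\log^2n)^p$ on $[0,p\eps]$. So the $p$th finite difference satisfies
\[
\Bigl|\sum_{j=0}^p(-1)^j\binom pjF(j\eps)\Bigr|\le6n\,(6p\eps\log^2n)^p\le6n^{2-C}\le\frac1m .
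\]
Moving the terms with $j\ge1$ to the other side proves the lemma.
\end{proof}

\subsection{One step (an approximate solve suffices)}
For a demand $d$ summing to zero, let $\varrho(d)$ be the shortest vector with $A^\top\varrho(d)=d$, and put $\|d\|_g=\|\varrho(d)\|$. The vector $\varrho(d)$ lies in the range of $P$. It lies in the range of $Z$ exactly when $d$ is supported on $T$. We measure the error in the weights by
\[
\psi=\log w-\log\tau(g),\qquad \Phi=\sum_e\cosh(\lambda\psi_e).
\]

\begin{definition}[Good state]
A state is good if $\beta\le2n^2$, $\Phi\le16mn$, and $Bf=d_T+d'$, where $d_T$ is a demand supported on $T$ and
\[
\|d_T\|_g\le2\eps^2k\alpha,\qquad \|d'\|_g\le\delta\alpha .
\]
\end{definition}

\begin{lemma}[Basic bounds]\label{lem:basic}
In a good state, $\|\psi\|_\infty\le\eps/20$, $w\ge1/(2m)$, $w(E)\le6pn$, and $\|\log g\|_\infty=O(\log n)$. Moreover,
\begin{equation}\label{eq:lev}
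P_{ee}\le w_e/\eps,\qquad Z_{ee}\le w_e/(\eps\kappa).
\end{equation}
\end{lemma}
\begin{proof}
The bound on $\Phi$ gives $\|\psi\|_\infty\le\lambda^{-1}\log(32mn)\le\eps/20$, and hence the bounds on $w$. In particular, $g\le2mu^2$.

Let $\varrho=\varrho(Bf)$. Then $\hat f=f-\sqrt g\,\varrho$ is a circulation, so $s^\top\hat f=-\beta c^\top\hat f$. Using $|q|(\frac\pi2-\arctan|q|)\le1$, we get
\begin{equation}\label{eq:gap}
\frac\pi2\sum_ew_e|q_e|-w(E)\ \le\ s^\top f\ =\ -\beta c^\top\hat f+\langle\sqrt w\,\chi,\varrho\rangle .
\end{equation}
The right side is at most $n^{O(1)}$. Thus $|q|\le n^{O(1)}$ and $g\ge n^{-O(1)}$. Lemma~\ref{lem:dominate} now gives~\eqref{eq:lev}, since $\tau\le2w$ and $2^{p+1}\le1/\eps$.
\end{proof}

A step uses a \emph{label} $\gamma_e$ on each arc, satisfying
\begin{equation}\label{eq:label}
|w_e\gamma_e-\sinh(\lambda\psi_e)|=O(\lambda\delta)\cosh(\lambda\psi_e).
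\end{equation}
Define the norm $\|x\|_\diamond=\max\{\|x\|_\infty/\eta,\ \|x\|_w/\alpha\}$, and let $\|\cdot\|_*$ be its dual. Let $\omega$ minimize $\langle w\gamma,\omega\rangle$ subject to $\|\omega\|_\diamond\le1$. By Lagrange multipliers, we may take
\begin{equation}\label{eq:omega}
\omega=-\eta\clip(\ell\gamma,-1,1),
\end{equation}
where $\ell\in(0,\infty]$ is the largest scalar for which $\|\omega\|_w\le\alpha$. Binary search finds $\ell$ with $O(\log n)$ global sums. Given a correction $\Delta y$, the step sets
\begin{equation}\label{eq:update}
w\leftarrow e^\omega w,\qquad y\leftarrow e^\theta(y+\Delta y),\qquad
\beta\leftarrow e^\theta\beta,\qquad \kappa\leftarrow\min\{K,e^\theta\kappa\}.
\end{equation}
The correction should approximately solve $L\Delta y=A^\top a$, where
\[
a=\sqrt w\,\chi\,(\omega-\theta).
\]

\begin{lemma}[One step]\label{lem:step}
Suppose that the state is good and $\|A\Delta y-Pa\|\le2\eps^2\alpha$. Then:
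\begin{enumerate}[label=(\alph*)]
\item the step changes each of $\log w$, $\log g$, $\psi$, and $\chi$ by $O(1)$ in the norm $\|\cdot\|_\diamond$;
\item it changes $Bf$ by $A^\top(A\Delta y-a)$, plus a demand of $\|\cdot\|_g$-norm $O(\eta\alpha)$;
\item the new value of $\Phi$ is at most $\max\{\Phi,8mn\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Linearization.} Put $\zeta=A\Delta y/\sqrt w$ and $\xi=\zeta-\chi(\omega-\theta)$. We have $\|\theta\one\|_w\le\eps^2\alpha$, so $\|\zeta\|_w\le2\alpha$. Since $\sqrt w\,\zeta$ is in the range of $P$, \eqref{eq:lev} gives $\|\zeta\|_\infty\le2\alpha/\sqrt\eps=o(\eps\eta)$. Thus $\mu=|\omega|+|\zeta|+\theta$ has $\|\mu\|_\infty\le2\eta$ and $\|\mu\|_w\le4\alpha$.

By~\eqref{eq:state}, the new value of $q$ is $q'=q+\sqrt{1+q^2}\,\tilde\xi$, where
\[
\tilde\xi=e^{\theta-\omega}(\chi+\zeta)-\chi=\xi+O(\mu^2).
\]
Consequently $1+q'^2=(1+q^2)(1+2\chi\tilde\xi+\tilde\xi^2)$. It follows that $\chi$ changes by $O(\mu)$, and that
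\[
\Delta f=\sqrt{gw}\int_0^{\tilde\xi}\frac{dt}{1+2\chi t+t^2}=\sqrt{gw}\,\bigl(\xi+O(\mu^2)\bigr),\qquad
\Delta\log g=-\omega-2\chi\xi+O(\mu^2).
\]
The first formula proves (b), because $\sqrt w\,\xi=A\Delta y-a$.

\emph{The feedback.} Write $x=\Delta\log g$. Coordinatewise, $x=(2\chi^2-1)\omega+o(\eps\eta)$. With $Y=\diag(\chi)$, the hypothesis on $\Delta y$ also gives
\[
\bigl\|\sqrt w\,x+\bigl(I-2Y(I-P)Y\bigr)\sqrt w\,\omega\bigr\|=O(\eps^2\alpha).
\]
The matrix $Y(I-P)Y$ lies between $0$ and $I$. These two estimates show that $\|x\|_\diamond\le1+o(\eps)$.

Move $\log g$ along the segment to its new value. As long as $\tau$ is within a factor $e^{\eps/10}$ of $w$, Lemma~\ref{lem:contract} bounds the speed of $\log\tau$ by $2\eta$ on each arc. Hence $\tau$ stays in that range throughout. The subsequent change of $\kappa$ moves $\log\tau$ by at most $\theta$ on each arc. Integrating Lemma~\ref{lem:contract}, we obtain
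\[
\|\Delta\log\tau\|_\diamond\le e^{\eps/10}(1-\eps)(1+o(\eps))+O(\eps^2)\le1-\eps/2 .
\]
Since $\Delta\psi=\omega-\Delta\log\tau$, this completes (a), with $\|\Delta\psi\|_\diamond\le2$. By the choice of $\omega$, it also gives $\langle w\gamma,\Delta\psi\rangle\le-\frac\eps2\|w\gamma\|_*$.

\emph{The soft maximum.} Let $h=\cosh(\lambda\psi)$. By~\eqref{eq:label} and $|\sinh|\ge\cosh-1$, we have $\|w\gamma\|_*\ge(1-o(1))\|h\|_*-m$. Taylor's theorem and~\eqref{eq:label} give
\[
\Delta\Phi\le\lambda\langle w\gamma,\Delta\psi\rangle+\lambda\,O(\lambda\delta+\lambda\eta)\|h\|_*
\le\lambda\eps\bigl(m-\|h\|_*/4\bigr).
\]
Also $\|h\|_*\ge\Phi/\|\one\|_\diamond\ge\Phi/n$. So $\Phi$ does not increase when $\Phi\ge4mn$. It never more than doubles, because $\lambda\|\Delta\psi\|_\infty=o(1)$. This proves (c).
\end{proof}

\subsection{One phase (old global solves stay accurate)}
In this subsection $\kappa=K$. A phase consists of $k$ steps, and a superscript $0$ marks a value at its start.

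To compute a \emph{fresh label}, take an estimate $\hat\psi_e$ within $\delta$ of $\psi_e$, and round $\sinh(\lambda\hat\psi_e)/w_e$ to a signed integer power of $1+\delta$. Use the label $0$ if $|\sinh(\lambda\hat\psi_e)|<\delta$. In good states only $O(\delta^{-1}\log n)\le\eps^{-5}$ labels are possible. All labels used by Algorithm~\ref{alg:phase}, fresh or retained, satisfy~\eqref{eq:label}.

\begin{algorithm}[H]
\caption{One phase}\label{alg:phase}
\begin{enumerate}[label=\arabic*:,leftmargin=2em,itemsep=2pt]
\item Compute fresh labels. For each label value $j$, let $E_j$ be its class of arcs. Call $j$ \emph{heavy} if $w^0(E_j)\ge2k^2$, and put $a_j=\sqrt{w^0}\,\chi^0\one_{E_j}$.
\item \emph{Global solves.} For each heavy $j$, let $z_j$ be the restriction to $T$ of a solution of $L^0z=(A^0)^\top a_j$. Let $z_*$ be the restriction to $T$ of a solution of $L^0z=Bf^0$.
\item Repeat $k$ times:
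\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item Estimate $\psi$. An arc uses its initial label if $|\log(w_e/w_e^0)|\le\delta$ and $|\hat\psi_e-\hat\psi^0_e|\le3\delta$. Otherwise it uses a fresh label.
\item Compute $\ell$, $\omega$, and $a$. For heavy $j$, put $t_j=-\eta\clip(\ell j,-1,1)-\theta$.
\item Set $\Delta y|_T=\bar z-z_*/k$, where $\bar z=\sum_{j\text{ heavy}}t_jz_j$.
\item \emph{Local solve.} Extend $\Delta y$ so that $L\Delta y=A^\top a-Bf$ outside $T$.
\item Apply~\eqref{eq:update}.
\end{enumerate}
\end{enumerate}
\end{algorithm}

For $z\in\mathbb R^T$, define $\cE z=(I-Q)A\tilde z$, where $\tilde z$ is any extension of $z$ to all vertices. This does not depend on the extension. The range of $\cE$ is the range of $Z$. Line~2 gives
\begin{equation}\label{eq:stored}
\cE^0z_j=Z^0a_j,\qquad \cE^0z_*=Z^0\varrho^0(Bf^0).
\end{equation}
For a demand $d$ supported on $T$, we have
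\begin{equation}\label{eq:dual}
\|d\|_g=\max\{d^\top z:\|\cE z\|\le1\}.
\end{equation}

The next two lemmas concern a moment of a phase at which the state is good and all earlier steps have satisfied the hypotheses of Lemma~\ref{lem:step}.

\begin{lemma}[Slow drift]\label{lem:drift}
For every $z$, we have $\|\cE z-\cE^0z\|\le\delta\|\cE^0z\|$. Consequently $\|Z-Z^0\|=O(\delta)$.
\end{lemma}
\begin{proof}
Differentiate $\cE z$ in a direction $x$, choosing the extension with $A\tilde z=\cE z$ at the current conductances. By~\eqref{eq:dproj} and $Q\cE z=0$,
\[
\partial(\cE z)=\tfrac12(I-Q)X\cE z-\tfrac12QX\cE z=\tfrac12(I-2Q)X\cE z .
\]
The matrix $I-2Q$ is orthogonal, and $|(\cE z)_e|\le\sqrt{Z_{ee}}\,\|\cE z\|$. Along the segment traversed by $\log g$ in one step we have $\tau\le2w$, so Lemma~\ref{lem:dominate} gives $Z_{ee}\le w_e/(\eps K)$ there. Hence
\[
\|\partial(\cE z)\|\le\frac{\|x\|_w}{\sqrt{\eps K}}\,\|\cE z\| .
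\]
Each step has $\|x\|_w=O(\alpha)$, and $k\alpha/\sqrt{\eps K}=o(\delta)$. Integration proves the first claim.

It follows that a unit vector in the range of either $Z$ or $Z^0$ is within $O(\delta)$ of the other range. The second claim follows from $Z-Z^0=(I-Z^0)Z-Z^0(I-Z)$.
\end{proof}

\begin{lemma}[Prediction]\label{lem:predict}
The vector $\bar z$ of the current step satisfies $\|\cE\bar z-Za\|=O(\delta\alpha)$.
\end{lemma}
\begin{proof}
Call an arc \emph{changed} if the total variation of $\log w_e$, $\psi_e$, and $\chi_e$ so far in the phase exceeds $\delta$. Let $F$ be the set of changed arcs. Every step up to and including the one in which $e$ becomes changed starts with $w_e\ge w_e^0/2$. Lemma~\ref{lem:step}(a) and the triangle inequality therefore give $\delta\sqrt{w^0(F)}=O(k\alpha)$. Thus $w^0(F)\le k^2$.

An unchanged arc of $E_j$ uses its initial label, so $\omega_e-\theta=t_j$ when $j$ is heavy. At least half the initial weight of each heavy class is unchanged. The vector $\bar a=\sum_{j\text{ heavy}}t_ja_j$ therefore satisfies
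\[
\|\bar a\|^2\le2\sum_{j\text{ heavy}}t_j^2\,w^0(E_j\setminus F)=O(\|\omega-\theta\|_w^2)=O(\alpha^2).
\]

Let $F'$ be the union of $F$ and the classes that are not heavy. Outside $F'$ we have $|a_e-\bar a_e|=O(\delta)\sqrt{w_e}\,|\omega_e-\theta|$, so this part of $a-\bar a$ has norm $O(\delta\alpha)$. The part on $F'$ has norm $O(\alpha)$. Since $w^0(F')\le3k^2\eps^{-5}$, \eqref{eq:lev} gives
\[
\|Z^0\diag(\one_{F'})\|^2\le\sum_{e\in F'}Z^0_{ee}\le\frac{3k^2}{\eps^6K}\le\delta^2 .
\]
Hence $\|Z^0(a-\bar a)\|=O(\delta\alpha)$. By~\eqref{eq:stored}, $\cE^0\bar z=Z^0\bar a$. Lemma~\ref{lem:drift} replaces $\cE^0$ by $\cE$ and $Z^0$ by $Z$ at a further cost of $O(\delta\alpha)$.
\end{proof}

\begin{lemma}[Phase invariant]\label{lem:phase}
Suppose that a phase starts in a good state with $\|d_T\|_g\le\eps^2k\alpha$. As long as $\beta\le2n^2$, all its states are good, and it ends with $\|d_T\|_g\le\eps^2k\alpha$.
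\end{lemma}
\begin{proof}
We argue by induction on the steps. Let $\varrho=\varrho(Bf)$, and note that $Q\varrho=Q\varrho(d')$. Lines 3(c) and 3(d) say that
\[
A\Delta y=Q(a-\varrho)+\cE\bar z-\cE z_*/k .
\]
Lemmas~\ref{lem:drift} and~\ref{lem:predict} and equation~\eqref{eq:stored} give
\[
\|A\Delta y-Pa\|\le\delta\alpha+O(\delta\alpha)+(1+\delta)(\eps^2k\alpha+\delta\alpha)/k\le2\eps^2\alpha .
\]
So Lemma~\ref{lem:step} applies, and it preserves the bound on $\Phi$.

Take the error term of Lemma~\ref{lem:step}(b) as the new $d'$. The conductances change by a factor $1+O(\eta)$, so its norm is $O(\eta\alpha)\le\delta\alpha$. The rest of the new demand is
\begin{equation}\label{eq:newdemand}
d_T+A^\top\bigl(Z\varrho(d')+\cE\bar z-Za\bigr)-\tfrac1kA^\top\cE z_* ,
\end{equation}
which is supported on $T$. By~\eqref{eq:dual} and Lemma~\ref{lem:drift}, the norms of demands supported on $T$ agree within $1+O(\delta)$ at all times of the phase. The middle term of~\eqref{eq:newdemand} has norm $O(\delta\alpha)$.

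The demand $A^\top\cE z_*$ acts on $\mathbb R^T$ as the functional $z\mapsto\langle\cE z,\cE z_*\rangle$. By Lemma~\ref{lem:drift}, it is within $O(\delta k\alpha)$ of $(A^0)^\top\cE^0z_*$. By~\eqref{eq:stored}, the latter is within $\delta\alpha$ of $d_T^0$. After $i$ steps we therefore have
\[
\|d_T-(1-i/k)\,d_T^0\|_g=O(i\delta\alpha).
\]
Since $\delta=o(\eps^2)$, both bounds on $d_T$ follow.
\end{proof}

\subsection{Starting and rounding}
\begin{proof}[Proof of Theorem~\ref{thm:solves}]
Apply Lemma~\ref{lem:normal}. The algorithm has four stages.

\emph{Initial weights.} Set $y=0$, $\beta=0$, and $\kappa=1$. Then $f=0$, $g=u^2/w$, and $\sigma_e=R_{ee}$, which is $g_e$ times the effective resistance of $e$ in its cluster. By Rayleigh monotonicity, the map $w\mapsto w\,\tau(u^2/w)$ is coordinatewise nondecreasing. It is also homogeneous of degree one. Its square root is therefore a contraction with factor $1/2$ in the metric $\|\log w-\log w'\|_\infty$.

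Iterate this square root from $w=\one$, using estimates of $\tau$. The weights stay within $[1/(2m),2p+2]$. After $O(\log n)$ iterations, $\|\psi\|_\infty=O(\delta)$. Thus $\Phi\le2m$ and the state is good.

\emph{Boundary weights.} Take steps with fresh labels and $\Delta y=0$ until $\kappa=K$. Here $\beta$, $\chi$, $a$, and $f$ remain zero. Lemma~\ref{lem:step} applies and keeps $\Phi\le8mn$.

\emph{Costs.} Set $\beta$ to a sufficiently small inverse polynomial. This makes $q$ polynomially small. By Lemma~\ref{lem:contract}, $\Phi$ at most doubles, and $\|Bf\|_g\le2\|q\|_w\le\delta\alpha$. The state is good with $d_T=0$. Run phases until $\beta\ge n^2$ for the first time. By Lemma~\ref{lem:phase}, the final state is good.

\emph{Rounding.} One global solve computes $\varrho=\varrho(Bf)$ and the circulation $\hat f=f-\sqrt g\,\varrho$. By~\eqref{eq:lev},
\[
|\varrho_e|\le\sqrt{Z_{ee}}\,\|d_T\|_g+\sqrt{P_{ee}}\,\|d'\|_g\le\sqrt{w_e}.
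\]
Thus $|\hat f-f|\le u/\sqrt{1+q^2}\le u(\frac\pi2-\arctan|q|)$, so $\hat f$ is feasible. An optimum $f^*$ satisfies $-\beta c^\top f^*=s^\top f^*\le\frac\pi2\sum_ew_e|q_e|$. Combining this with~\eqref{eq:gap} gives
\[
\beta\,(c^\top\hat f-c^\top f^*)\le w(E)+\langle\sqrt w\,\chi,\varrho\rangle\le2w(E)\le12pn .
\]
The additional cost is below $1/4$. By Lemma~\ref{lem:normal}, rounding $\hat f+\frac\pi2u$ to the nearest integer on each arc gives an optimal flow.

\emph{Counting.} There are $O(\theta^{-1}\log n)=n^{1/2+o(1)}$ steps, each using $n^{o(1)}$ local solves, global sums, and rounds. There are $n^{1/2+o(1)}/k=\sqrt r\,n^{o(1)}$ phases, each using $n^{o(1)}$ global solves. Parallel arcs need no extra communication, since the solves use only the total conductance and total right-hand side on each link.

\emph{Precision.} By Lemma~\ref{lem:basic}, all transmitted quantities are polynomially bounded, and all conductances, weights, and nonzero labels are at least inverse polynomial. Solves, transmitted numbers, and the search for $\ell$ can thus be made accurate to any inverse polynomial with $O(\log n)$ bits. The resulting errors perturb the estimates of $\tau$, the value $\langle w\gamma,\omega\rangle$, and the vector $A\Delta y$, whose error is included in the new $d'$. The error terms allowed above absorb all three, and the margin of $1/4$ absorbs the error in the final solve.
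\end{proof}

\section{Applications}\label{sec:apps}
\subsection{Dividing a network}
A dense graph need not have sparse edge cuts between well-connected regions. We first replace it by a sparse virtual graph whose edge cuts correspond to small vertex boundaries.

\begin{lemma}[Fast local solves]\label{lem:division}
Let $n^{\Omega(1)}\le h\le n$. In $h^4n^{o(1)}+O(D)$ rounds, a network can compute, with high probability, a division of boundary size $\tO(n/h)$ whose local solves take $h^2n^{o(1)}$ rounds.
\end{lemma}
\begin{proof}
\emph{Pieces.} Apply (T3) with an inverse polylogarithmic $\phi$ that cuts at most half the links, and repeat on the cut links. This partitions the links into \emph{pieces} of inverse polylogarithmic conductance, with each vertex in $O(\log n)$ pieces. By (T4), all pieces can route messages simultaneously in $n^{o(1)}$ rounds.

Number the vertex set $X$ of each piece cyclically. Add virtual edges $\{i,i+2^j\}$ for all $i$ and all $2^j<|X|$. Let $H$ be the union of these edges over all pieces. It has degree $O(\log^2n)$, and a round of $H$ can be simulated in $n^{o(1)}$ rounds. Apply (T3) to $H$ with $\phi=1/h$, obtaining parts $U_1,U_2,\ldots$. Each virtual edge has multiplicity $O(\log n)$, so $\tO(n/h)$ virtual edges are cut, counted with multiplicity.

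\emph{Clusters.} If more than half of a piece $X$ lies in $U_i$, assign all its links to cluster $i$. Otherwise make the piece a cluster on its own. Call a pair $(X,v)$ with $v\in X$ \emph{foreign} unless $X$ is assigned to some cluster $i$ and $v\in U_i$. A piece has at most $2(|X|-\max_i|X\cap U_i|)$ foreign pairs.

For a shift $d$, join each $i\in X$ to $i+d$ by virtual edges according to the binary expansion of $d$. These paths use each virtual edge of $X$ at most once. For a uniformly random $d$, the expected number of paths with ends in different parts is at least $|X|-\max_i|X\cap U_i|$. So at least this many virtual edges of $X$ are cut. There are therefore $\tO(n/h)$ foreign pairs in total. A vertex in $t\ge2$ clusters belongs to at least $t-1\ge t/2$ foreign pairs, which bounds the boundary size.

\emph{Routing.} In a piece assigned to cluster $i$, match the foreign vertices to distinct proxies in $X\cap U_i$. Each vertex serves as proxy $O(\log n)$ times. A message within the cluster travels through a piece to its sender's proxy, then through $H[U_i]$, and then out from its recipient's proxy. Vertices of $U_i$ act as their own proxies.

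Prefix sums on a breadth-first tree of $H[U_i]$ number the vertices of the cluster and those of $U_i$. The vertex of $U_i$ numbered $j$ forwards messages addressed to numbers congruent to $j$ modulo $|U_i|$. By (T4), a hybrid round in all clusters takes $h^2n^{o(1)}$ rounds. A cluster consisting of one unassigned piece routes directly.

\emph{Solving.} A cluster with at most $h$ vertices gathers the system of each component at one vertex in $\tO(h^2)$ rounds. In a larger cluster, polynomials in $n$ are polynomials in the cluster size, and we apply (T2).

A principal submatrix has the form $L'+\diag(x)$ with $L'$ a Laplacian and $x\ge0$. To solve it with right-hand side $b$, take two copies of the graph of $L'$, join the copies of each vertex $v$ with conductance $x_v/2$, and use the right-hand side $(b,-b)$. If a graph is disconnected, add a spanning path of sufficiently small inverse polynomial conductance, simulated by hybrid messages. This changes the potential drops on the original edges by an arbitrarily small inverse polynomial.
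\end{proof}

\subsection{Flows, cuts, and matchings}\label{sec:flows}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:division}, Theorem~\ref{thm:solves}, and (T1). Up to $n^{o(1)}$ factors, the number of rounds is
\[
h^4+\sqrt n\,(h^2+D)+\sqrt{n/h}\,(\sqrt n+D).
\]
Take $h=n^{1/5}$.
\end{proof}

To prove the first three parts of Corollary~\ref{cor:apps}, let every vertex simulate a copy of itself. Join the copies along a breadth-first tree by opposite arcs of zero cost and large capacity. The copies act as one \emph{hub} that may be adjacent to every vertex, at constant overhead.

For maximum flow, add a return path from $t$ through the hub to $s$, of cost $-1$, and compute a minimum-cost circulation. The vertices reachable from $s$ in the original residual graph form a minimum cut, and (T5) finds them within our bound. For bipartite matching, add unit arcs from the hub to the left side and from the right side to the hub. Direct each edge from left to right, with unit capacity and its negated weight as cost.

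\begin{remark}[Known topology]\label{rem:known}
If the network, but not the flow instance, is known in advance, the division costs nothing to construct. Each $H[U_i]$ then embeds a bounded-degree expander on $U_i$ with congestion and dilation $\tO(h)$~\cite{LR99}. Routing on this expander reduces a hybrid round to $hn^{o(1)}$ rounds. Gather only the clusters of size at most $\sqrt h$, and take $h=n^{1/3}$. The total becomes $n^{o(1)}(n^{5/6}+\sqrt n\,D)$.
\end{remark}

\subsection{Constructing the proof labels}\label{sec:labels}
\paragraph{The certificate.}
Let there be at most one arc per ordered pair, with capacities $\bar u_e\le W=n^{O(1)}$, and put $Q_0=16n^2W$. The verifier of~\cite{Tra26} accepts a value $F$ given potentials $y_v\in[0,n-1]\cup[n,2n-1]$ that satisfy three conditions. They must be multiples of $1/Q_0$. They must have $y_s\ge n$ and $y_t\le n-1$. Finally, the assignment $\bar u\clip(B^\top y,0,1)$ must have the net outflows of an $st$-flow of value $F$, within $1/(8n)$ at every vertex.

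\begin{proof}[Proof of the last part of Corollary~\ref{cor:apps}]
Compute the maximum-flow value $F$ and the source side $U$ of a minimum cut. Replace each arc $e$ by $Q_0$ parallel arcs of capacity $\bar u_e$ and costs $1,\ldots,Q_0$. This is a discretization of the quadratic energy used in~\cite{Tra26}. Use Theorem~\ref{thm:main} to send $Q_0F$ units from $s$ to $t$ at minimum cost.

Let $-i_v$ be the residual distance to $v$ from a hub with zero-length arcs to all vertices. These distances are computed by (T5), and $0\le i_v\le(n-1)Q_0$. The copy of $e$ with cost $j$ is full if $j<(B^\top i)_e$ and empty if $j>(B^\top i)_e$. Hence the total flow on its copies, divided by $Q_0$, is within $W/Q_0$ of $\bar u_e\clip((B^\top i)_e/Q_0,0,1)$.

These scaled totals form a maximum flow, which fills the arcs leaving $U$ and leaves those entering $U$ empty. Set $y=i/Q_0+n\one_U$. The clipped amounts are now exact on arcs across the cut and unchanged on the others. The error at a vertex is at most $2(n-1)W/Q_0<1/(8n)$, so all three conditions hold.
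\end{proof}

\section{Open problems}
\begin{enumerate}
\item \textbf{Large diameter.} Is exact flow sublinear for every $D\le n^{1-\Omega(1)}$? Our term $\sqrt n\,D$ comes from the global sums that normalize each step.
\item \textbf{The right exponent.} The lower bound is $\widetilde\Omega(\sqrt n+D)$. Can a hierarchy of divisions, with one update rate per level, approach it more closely?
\item \textbf{Derandomization.} Is there a deterministic sublinear algorithm?
\end{enumerate}

\end{document}
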